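\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{dfn}{Definition}[section]
\newtheorem{them}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\CC{\mathbb{C}}
\def\ind{\mathrm{ind}}
\def\Vol{\mathrm{Vol}}
\def\Area{\mathrm{Area}}

\begin{document}

\title[Sharp systolic inequalities]{Sharp systolic inequalities for quarter-pinched spheres and dynamically convex lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the shortest closed geodesic of a strictly $1/4$-pinched Riemannian two-sphere satisfies $\ell^{2}\leq \pi\,\Area$, with equality exactly for Zoll metrics. This was known for pinching constants above $0.8307\ldots$. We also prove the sharp systolic inequality for every dynamically convex contact form on $L(p,1)$ with $p\geq 3$. It implies Viterbo's inequality for dynamically convex domains in $\CC^{2}$ which are invariant under multiplication by $e^{2\pi i/p}$. The proofs refill the binding of a Birkhoff section of disk type to obtain a three-sphere, and then combine an index computation for $J$-holomorphic curves without negative ends with the volume asymptotics of the ECH spectrum.
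\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}
\subsection{Introduction}
Let $\ell_{\min}$ be the length of a shortest non-constant closed geodesic on a Riemannian two-sphere. Croke \cite{Cr} proved that $\ell_{\min}^{2}/\Area$ is bounded, and Rotman \cite{Ro} obtained the bound $32$. The ratio equals $\pi$ for the round metric. More generally it equals $\pi$ for Zoll metrics, that is, metrics whose geodesics are all simple, closed and of the same length \cite{We}. The singular sphere of Calabi and Croke has the larger ratio $2\sqrt{3}$, so the inequality
\begin{equation}\label{eq:sys}
\ell_{\min}^{2}\leq \pi\,\Area
\end{equation}
needs a hypothesis.

Babenko and Balacheff conjectured that (\ref{eq:sys}) holds near the round metric; see \cite{Ba}. Abbondandolo, Bramham, Hryniewicz and Salom\~ao \cite{ABHS1} confirmed this. They proved (\ref{eq:sys}) when the curvature $K$ is positive and
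\[
\min K/\max K>(4+\sqrt{7})/8=0.8307\ldots,
\]
and left open how far this constant can be lowered. They later proved (\ref{eq:sys}) near any Zoll metric \cite{ABHS2} and for spheres of revolution \cite{ABHS4}. The arguments of \cite{ABHS1,ABHS2} use generating functions, and so require a return map which is monotone in a suitable sense. The classical pinching constant $1/4$ gives instead a condition on periodic orbits: the geodesic flow is dynamically convex, as Harris and Paternain showed \cite{HP}.

There is a parallel problem for a contact three-manifold $(Y,\lambda)$. Write $R$ for the Reeb vector field, $A(y)=\int_{y}\lambda$ for the action of a periodic orbit, and $\Vol(Y,\lambda)=\int_{Y}\lambda\wedge d\lambda$. Periodic orbits may be multiply covered. A contact form on a lens space is dynamically convex if its contractible periodic orbits have Conley--Zehnder index at least $3$. Boundaries of strictly convex domains in $\CC^{2}$ have this property \cite{HWZ}.

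Viterbo's inequality $c(X)^{2}\leq 2\,\mathrm{vol}(X)$ compares a symplectic capacity with the Euclidean volume. It fails for general dynamically convex domains \cite{ABHS3}, and even for convex ones \cite{HO}. It does hold for monotone toric domains and for convex domains invariant under the Hopf circle action \cite{GHR}. Other circle actions are studied in \cite{MRV}, and convex domains with finite symmetry in \cite{CT}.

In this paper we treat the two problems together. The method grows out of Shibata's work \cite{Shi} on the first ECH spectrum of $L(3,1)$.

\subsection{Quarter-pinched spheres}
Our first theorem lowers the pinching constant to $1/4$.

\begin{them}\label{thm:sphere}
Suppose that a smooth Riemannian two-sphere has positive curvature and $\min K/\max K>1/4$. Then $\ell_{\min}^{2}\leq\pi\,\Area$. Equality holds if and only if the metric is Zoll.
\end{them}

\subsection{The volume of a lens space and Birkhoff sections}
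Let $L(p,1)$ be the quotient of $S^{3}\subset\CC^{2}$ by multiplication by $e^{2\pi i/p}$. All contact forms are positive for the quotient orientation. Following \cite{Shi}, let $\mathcal{S}_{p}$ be the set of simple periodic orbits which are $p$-unknotted and have rational self-linking number $-1/p$. Here $\gamma$ is $p$-unknotted if $\gamma^{p}$ bounds an immersed disk whose interior is embedded in the complement of $\gamma$. Such a disk is a Birkhoff section if its interior is transverse to $R$ and meets every other trajectory in both forward and backward time.

\begin{them}[\cite{HrS,Sch}]\label{thm:known}
Let $\lambda$ be a dynamically convex contact form on $L(p,1)$. Then $\mathcal{S}_{p}\neq\emptyset$. For each $\gamma\in\mathcal{S}_{p}$, the orbit $\gamma^{p}$ bounds a Birkhoff section of disk type, which is a page of a rational open book decomposition all of whose pages are Birkhoff sections.
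\end{them}

Our second theorem needs no non-degeneracy assumption.

\begin{them}\label{thm:lens}
Let $p\geq 3$ and let $\lambda$ be a dynamically convex contact form on $L(p,1)$. Then
\[
p\Big(\inf_{\gamma\in\mathcal{S}_{p}}A(\gamma)\Big)^{2}\leq \Vol(L(p,1),\lambda).
\]
\end{them}

Equality holds for the quotient of the round sphere.

\begin{cor}\label{cor:viterbo}
Let $X\subset\CC^{2}$ be a dynamically convex star-shaped domain or a convex body. Suppose that $e^{2\pi i/p}X=X$ for some $p\geq3$. Then $c(X)^{2}\leq 2\,\mathrm{vol}(X)$ for every normalized symplectic capacity $c$.
\end{cor}

\begin{proof}[\bf Proof of Corollary \ref{cor:viterbo}]
An invariant convex body can be approximated by smooth, strictly convex invariant domains, so it suffices to treat the first case. An orbit $\gamma\in\mathcal{S}_{p}$ of the quotient of $\partial X$ lifts to an unknotted orbit with self-linking number $-1$ and action $pA(\gamma)$. By Edtmair's theorem \cite{Ed}, the cylindrical capacity of $X$ is the least action of such an orbit. It is also the largest normalized capacity. Hence
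\[
c(X)^{2}\leq p^{2}\Big(\inf_{\gamma\in\mathcal{S}_{p}}A(\gamma)\Big)^{2}\leq p\,\Vol(L(p,1),\lambda)=2\,\mathrm{vol}(X).\qedhere
\]
\end{proof}

Both theorems follow from one estimate. Fix $\gamma\in\mathcal{S}_{p}$ and a Birkhoff section as in Theorem \ref{thm:known}. For a periodic orbit $y$ disjoint from $\gamma$, let $n(y)\geq1$ be its intersection number with the section. Let $\rho(y)$ be its rotation number, defined in \S\ref{sec:rot}.

\begin{them}\label{thm:core}
Let $p\geq2$ and let $\lambda$ be a dynamically convex contact form on $L(p,1)$. Let $\gamma\in\mathcal{S}_{p}$, $T=A(\gamma)$ and $0<\tau\leq T$. Suppose that every periodic orbit $y$ disjoint from $\gamma$ with
\begin{equation}\label{eq:low}
\rho(y)+\Big(1-\frac{2}{p}\Big)n(y)\leq1
\end{equation}
satisfies $n(y)=1$ and $A(y)\geq\tau$. Then
\[
\Vol(L(p,1),\lambda)\geq pT(2\tau-T).
\]
\end{them}

We do not claim that $1/4$ is the smallest constant for which Theorem \ref{thm:sphere} holds. Our argument also gives no bound for arbitrary dynamically convex forms on $S^{3}$ or $L(2,1)$.

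\subsection{Idea and outline of this paper}
We take two ideas from \cite{Shi}. The first is to compare the trivialization of the contact structure over a tube around the binding with the trivialization over the Birkhoff disk \cite[\S3]{Shi}. The second is that lower bounds on Conley--Zehnder indices leave very few $J$-holomorphic curves of small index without negative ends \cite[\S4]{Shi}.

We use them on an auxiliary manifold. Remove $\gamma$ and glue in a solid torus of volume about $pT^{2}$ so as to obtain a tight $S^{3}$. By the first idea, the left side of (\ref{eq:low}) is the rotation number in this $S^{3}$. By the second, every cycle representing the ECH contact invariant contains a generator made only of orbits which satisfy (\ref{eq:low}).

We then insert a layer of volume about $2\tau pT$ \emph{above} this $S^{3}$ in a symplectic cobordism. The lower bound on the actions of the orbits just mentioned shows that ellipsoids in the layer obey the same ECH obstructions as ellipsoids in the domain bounded by $S^{3}$. The volume asymptotics of ECH then give $2\tau pT\leq\Vol+pT^{2}$.

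Hutchings \cite{H5} earlier applied the volume asymptotics to a three-sphere built from a disk map, in order to find periodic points of small mean action. That argument gives no control on the period, which is what we need here.

Section \ref{sec:prelim} collects background. Section \ref{sec:deduce} deduces Theorems \ref{thm:sphere} and \ref{thm:lens} from Theorem \ref{thm:core}. Section \ref{sec:curves} contains the holomorphic curve arguments and Section \ref{sec:filling} the refilling. Theorem \ref{thm:core} is proved in Section \ref{sec:final}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Rotation number and Conley--Zehnder index}\label{sec:rot}
Let $y$ be a periodic orbit in $L(p,1)$, where $p=1$ means $S^{3}$. Trivialize the contact structure $\xi$ over a disk spanning $y^{p}$. We define $\rho(y)$ to be $1/p$ times the rotation number, in full turns, of the linearized flow along $y^{p}$. Equivalently, $\rho$ is computed from a global trivialization of $\xi^{\otimes p}$. We identify $\xi$ with $TY/\RR R$, so that $\rho$ is unchanged when the flow is reparametrized.

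We have $\rho(y^{k})=k\rho(y)$. The number $\rho$ is continuous when orbits converge and the contact forms converge in $C^{2}$. A contractible orbit has Conley--Zehnder index $\mu\geq3$ exactly when $\rho>1$. For a non-degenerate contractible orbit, $\mu=\lfloor\rho\rfloor+\lceil\rho\rceil$; see \cite{HWZ}. In particular, dynamical convexity implies $\rho(y)>1/p$ for every $y$.

\subsection{Properties of ECH}
We use embedded contact homology over $\ZZ/2$, and refer to \cite{H3} for the construction. Let $\lambda$ be a non-degenerate tight contact form on $S^{3}$. An orbit set $\alpha=\{(y_{i},m_{i})\}$ has action $A(\alpha)=\sum m_{i}A(y_{i})$ and an ECH index $I(\alpha)\in\ZZ$ relative to $\emptyset$. For a simple orbit $y$ with self-linking number $sl(y)$,
\begin{equation}\label{eq:index}
I(\{(y,d)\})=d^{2}sl(y)+\sum_{i=1}^{d}\mu(y^{i}).
\end{equation}
The action of a chain is the largest action of its generators. We need the following facts.

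\smallskip
\noindent\textbf{(E1)} For generic $J$, a $J$-holomorphic current from $\alpha$ to $\beta$ in the symplectization satisfies $I(\alpha)\geq I(\beta)$. Equality holds only for unions of trivial cylinders \cite{H3}.

\smallskip
\noindent\textbf{(E2)} Realize $(S^{3},\lambda)$ as the boundary of a star-shaped domain and complete the domain. A holomorphic current $\mathcal{C}$ in the completion has no negative end, and $I(\mathcal{C})$ is the index of its positive orbit set. An irreducible somewhere injective curve $C$ of genus $g(C)$ with ends at $y_{1},\dots,y_{r}$ satisfies
\begin{equation}\label{eq:fredholm}
I(C)\geq\ind(C)=2g(C)-2+\sum_{j=1}^{r}(\mu(y_{j})+1).
\end{equation}
Moreover $I(\mathcal{C}+\mathcal{C}')\geq I(\mathcal{C})+I(\mathcal{C}')+2\,\mathcal{C}\cdot\mathcal{C}'$ \cite[\S\S4--5]{H1}. This pairing is bilinear and non-negative on distinct irreducible curves. It satisfies
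\[
2\,C\cdot C\geq2g(C)-2+\ind(C)+h(C),
\]
where $h(C)$ is the number of ends at which $\mu$ is even.

\smallskip
\noindent\textbf{(E3)} A connected exact symplectic cobordism between non-degenerate contact manifolds induces a map $\Phi$ from the ECH of the positive boundary to that of the negative boundary \cite{HT,H2}. The negative boundary may be disconnected or empty. We have $\Phi[\emptyset]=[\emptyset]$, and $\Phi$ intertwines the $U$-map of any positive boundary component with that of any negative one. Fix an action bound and a cobordism-admissible $J$ which is generic on the ends. Below this bound, $\Phi$ is induced by a chain map whose coefficient from $\alpha$ to $\beta$ vanishes unless there is a broken $J$-holomorphic current from $\alpha$ to $\beta$ \cite[Theorem 1.9]{HT}.

\smallskip
\noindent\textbf{(E4)} $\mathrm{ECH}(S^{3},\lambda)$ has a basis $\{\sigma_{k}\}_{k\geq0}$, where $\sigma_{k}$ has index $2k$, $\sigma_{0}=[\emptyset]$ and $U\sigma_{k+1}=\sigma_{k}$. The least action of a cycle representing $\sigma_{k}$ is denoted by $c_{k}(\lambda)$. These numbers extend continuously to degenerate forms, and $c_{k}(\lambda)\leq c_{k}(e^{h}\lambda)$ for any function $h\geq0$ \cite{H2}. By \cite{CHR},
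\begin{equation}\label{eq:weyl}
\lim_{k\to\infty}c_{k}(\lambda)^{2}/k=2\,\Vol(S^{3},\lambda).
\end{equation}

\smallskip
\noindent\textbf{(E5)} Let $(E,\omega)=E_{1}\sqcup\dots\sqcup E_{N}$ be a union of irrational ellipsoids. The ECH differential of $\partial E$ vanishes. Put
\[
c_{k}(E)=\max_{k_{1}+\dots+k_{N}=k}\ \sum_{j}c_{k_{j}}(\partial E_{j}).
\]
Then $\lim_{k\to\infty}c_{k}(E)^{2}/k=2\int_{E}\omega^{2}$ \cite[\S8]{H2}.

\section{Proof of Theorems \ref{thm:sphere} and \ref{thm:lens}}\label{sec:deduce}
In this section we assume Theorem \ref{thm:core}.

\begin{proof}[\bf Proof of Theorem \ref{thm:lens}]
Let $\tau=\inf_{\mathcal{S}_{p}}A>0$ and take any $\gamma\in\mathcal{S}_{p}$. If $n(y)\geq2$, then
\[
\rho(y)+\Big(1-\frac2p\Big)n(y)>\frac1p+2-\frac4p\geq1 .
\]
So (\ref{eq:low}) implies $n(y)=1$. Such an orbit meets every page once. It is therefore a core of the solid torus $L(p,1)\setminus\gamma$, and is $p$-unknotted. Its preimage in $S^{3}$ is a one-strand braid for the lifted open book, and has self-linking number $-1$. Thus $y\in\mathcal{S}_{p}$ and $A(y)\geq\tau$.

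Theorem \ref{thm:core} gives $\Vol\geq pA(\gamma)(2\tau-A(\gamma))$. Now let $A(\gamma)$ tend to $\tau$.
\end{proof}

Next consider a metric on $S^{2}$, scaled so that $1/4<K\leq1$. Its geodesic flow is the Reeb flow of a contact form $\lambda$ on the unit tangent bundle $L(2,1)$. Action equals length, and $\Vol(L(2,1),\lambda)=2\pi\,\Area$. We use the same letter for a closed geodesic and its lift.

By Klingenberg's theorem the injectivity radius is at least $\pi$ \cite{Kl}. Hence every geodesic loop has length at least $2\pi$. Two distinct geodesic segments with the same endpoints also have total length at least $2\pi$. Indeed, otherwise both lie in the open ball of radius $\pi$ about one endpoint, and so coincide.

\begin{lem}\label{lem:geodesics}
\begin{enumerate}
\item A closed geodesic $y$ with $\rho(y)\leq1$ is simple, is traversed once, and has length less than $4\pi$.
\item The lift of a simple closed geodesic belongs to $\mathcal{S}_{2}$.
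\item Let $\gamma$ and $y$ be distinct oriented simple closed geodesics of length less than $4\pi$. Then $n(y)=1$ with respect to $\gamma$.
\end{enumerate}
\end{lem}

Orbits in $\mathcal{S}_{2}$ are not contractible. So (1) and (2) contain the theorem of \cite{HP} that $\lambda$ is dynamically convex.

\begin{proof}[\bf Proof of Lemma \ref{lem:geodesics}]
(1) Consecutive zeros of a normal Jacobi field correspond to half a turn in the global frame of $\xi$. By Sturm comparison,
\[
\rho(y)\geq\frac{\sqrt{\min K}}{2\pi}A(y)>\frac{A(y)}{4\pi}.
\]
Hence $A(y)<4\pi$, and $y$ cannot be split into two geodesic loops.

(2) The unit tangent lift of an immersed curve is positively transverse to $\xi$. Deform the metric to the round one, and the curve through embedded curves to a great circle. The lift of a great circle is the image of a Hopf fiber. It is $2$-unknotted and has rational self-linking number $-1/2$.

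(3) Suppose first that the two curves have different images. By the Gauss--Bonnet theorem they meet, and they do so transversely at $2k$ points with $k\geq1$.

Assume $k\geq2$. Each of the two disks bounded by $\gamma$ contains $k$ disjoint arcs of $y$, which cut off at least two bigons. No two of these four bigons share an edge, because otherwise one of the curves would consist of only two edges. Each bigon has perimeter at least $2\pi$. Hence $A(\gamma)+A(y)\geq8\pi$, a contradiction.

Thus $k=1$, and an ambient isotopy of $S^{2}$ takes the two curves to great circles. The same is true when $y$ is $\gamma$ with the opposite orientation. The lifts stay disjoint during the isotopy. So $n(y)$ has the same value as for the round metric, which is $1$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:sphere}]
Let $\gamma$ be a shortest closed geodesic and put $T=\ell_{\min}$. By \cite{CC}, $\gamma$ is simple. Toponogov's bound for simple closed geodesics gives $T\leq2\pi/\sqrt{\min K}<4\pi$; see \cite{Kl}. By Lemma \ref{lem:geodesics}, Theorem \ref{thm:core} applies with $p=2$ and $\tau=T$. Hence $2\pi\,\Area\geq2T^{2}$.

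Zoll metrics give equality by \cite{We}. For the converse we use a perturbation argument of \'Alvarez Paiva and Balacheff \cite{APB}. Suppose that equality holds. Let $Z$ be the union of the periodic orbits of action $T$, which is compact, and assume $Z\neq L(2,1)$. Choose a non-zero function $h\geq0$ whose support is disjoint from $Z$, and put $\lambda_{s}=e^{-sh}\lambda$.

For small $s>0$, the form $\lambda_{s}$ has no orbit of action less than $T$. Indeed, such orbits would meet the support of $h$. As $s\to0$, a subsequence of them would converge to an orbit in $Z$.

Since $K>0$, the linearized flow of $\lambda$ turns every vector at a speed bounded below by a positive constant in the global frame. The same holds for $\lambda_{s}$, uniformly for small $s$. So orbits $y_{s}$ of $\lambda_{s}$ with $\rho(y_{s})\leq1$ have bounded action. As $s\to 0$, any sequence of them has a subsequence converging to an orbit $y$ as in Lemma \ref{lem:geodesics}(1). If $y\neq\gamma$, then eventually $y_{s}$ is not contractible and $n(y_{s})=1$. If $y=\gamma$, then eventually $y_{s}$ avoids the support of $h$, and Lemma \ref{lem:geodesics} applies to $y_{s}$ itself.

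Thus for small $s$ the form $\lambda_{s}$ satisfies the hypotheses of Theorem \ref{thm:core} with the same $\gamma$ and $\tau=T$. This contradicts $\Vol(L(2,1),\lambda_{s})<2T^{2}$. Hence all geodesics are closed of length $T$. They are simple because $T<4\pi$.
\end{proof}

\section{$J$-holomorphic curves without negative ends}\label{sec:curves}
\begin{dfn}
Let $\lambda$ be a non-degenerate tight contact form on $S^{3}$ and let $L>0$. A periodic orbit of action less than $L$ is \emph{low} if $\mu=1$. We call $\lambda$ \emph{$L$-positive} if
\begin{enumerate}
\item every periodic orbit of action less than $L$ has $\mu\geq1$, and
\item every low orbit $y$ is simple and satisfies $1-A(y)/L<\rho(y)<1$.
\end{enumerate}
\end{dfn}

Condition (2) is modelled on the $L$-negative orbits of \cite{H4}. The next lemma adapts the index count of \cite[Proposition 4.1]{Shi} to forms which have low orbits.

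\begin{lem}\label{lem:cycle}
Let $\lambda$ be $L$-positive. Every cycle of action less than $L$ representing $[\emptyset]$ contains a generator, possibly empty, all of whose simple orbits are low.
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{lem:cycle}]
We may replace the cycle by its part of index zero. Apply (E3) to a star-shaped domain bounded by $(S^{3},\lambda)$. Since $\Phi[\emptyset]=1$, some generator $\beta$ in the cycle bounds a broken holomorphic current. Let $\mathcal{C}=\sum d_{j}C_{j}$ be its level in the completed domain, where the $C_{j}$ are distinct, irreducible and somewhere injective. By (E1) and (E2),
\begin{equation}\label{eq:sum}
0=I(\beta)\geq I(\mathcal{C})\geq\sum_{j}I(d_{j}C_{j}).
\end{equation}

Consider one term $dC$. All ends have $\mu\geq1$, so $\ind(C)\geq0$ by (\ref{eq:fredholm}).

Suppose $\ind(C)\geq1$. If $\ind(C)=1$, parity forces $h(C)\geq1$. Hence $C\cdot C\geq0$ in every case, and $I(dC)\geq dI(C)>0$.

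Suppose $\ind(C)=0$. Then $C$ is a plane asymptotic to a low orbit $y$. Since $dA(y)<L$, we have $\mu(y^{i})=2i-1$ for $1\leq i\leq d$. By (\ref{eq:index}),
\[
I(dC)=d^{2}(sl(y)+1)=d^{2}I(C)\geq0 .
\]

It follows from (\ref{eq:sum}) that every $C_{j}$ is a plane asymptotic to a low orbit, and that $I(\mathcal{C})=I(\beta)$. By (E1), $\beta$ is the positive orbit set of $\mathcal{C}$.
\end{proof}

We can now obstruct embeddings into a layer above $(S^{3},\lambda)$.

\begin{prp}\label{prp:layer}
Let $\lambda$ be $L$-positive. Let $\eta$ be a $1$-form on $S^{3}$ and $M$ a constant such that
\begin{enumerate}
\item $0<\eta(R)<M-1$,
\item $d\eta=u\,d\lambda$ for a function $u$ with $0\leq u\leq1$,
\item $\int_{y}\eta\leq A(y)$ for every low orbit $y$.
\end{enumerate}
Let $E$ be a finite disjoint union of closed irrational ellipsoids, symplectically embedded in
\[
\big((0,1)\times(S^{3}\setminus\mathrm{supp}\,u),\ d(\lambda+s\eta)\big),
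\]
where $s$ is the coordinate on $(0,1)$. If $4Mc_{k}(\lambda)<L$, then $c_{k}(E)\leq c_{k}(\lambda)$.
\end{prp}

\begin{proof}[\bf Proof of Proposition \ref{prp:layer}]
\emph{The cobordism.} Choose $\kappa>0$ so that $2\kappa<s<1-2\kappa$ on $E$. Consider the polygonal path of $1$-forms with vertices
\[
\tfrac12\lambda,\quad\lambda,\quad\lambda+\eta,\quad M\lambda,\quad2M\lambda .
\]
By (1), its velocity is positive on $R$. Round the corners to obtain a smooth path $\lambda_{s}$ with $\dot\lambda_{s}(R)>0$. We parametrize it so that $\lambda_{s}=\lambda+s\eta$ for $\kappa\leq s\leq1-\kappa$. By (2), the differential $d\lambda_{s}$ on $S^{3}$ is a positive function times $d\lambda$. Hence
\[
\omega=ds\wedge\dot\lambda_{s}+d\lambda_{s}
\]
is symplectic. Remove the interior of $E$ and adjust the primitive near $E$ by an exact form. This gives an exact cobordism from $(S^{3},2M\lambda)$ to $(S^{3},\frac12\lambda)\sqcup\partial E$.

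The splitting $\mathrm{span}(\partial_{s},R)\oplus\ker\dot\lambda_{s}$ is $\omega$-orthogonal. Choose a cobordism-admissible $J$ which preserves this splitting outside a small neighborhood of $E$. On the two ends modelled on $S^{3}$, let $J$ be obtained by scaling from a generic admissible almost complex structure for $\lambda$. We identify their chain complexes with that of $\lambda$, and measure actions at these ends with $\lambda$.

\emph{A broken current.} Choose $k_{1}+\dots+k_{N}=k$ realizing the maximum in (E5). Let $\zeta$ be the generator of $\partial E$ representing $\sigma_{k_{1}}\otimes\dots\otimes\sigma_{k_{N}}$, so that $A(\zeta)=c_{k}(E)$. Let $z$ be a cycle of action $c_{k}(\lambda)$ representing $\sigma_{k}$. Write its image under the chain map of (E3) as $\sum_{\zeta'}z_{\zeta'}\otimes\zeta'$, where $\zeta'$ runs over the generators of $\partial E$.

Each $z_{\zeta'}$ is a cycle, and its action is at most $4Mc_{k}(\lambda)<L$. If $U_{j}$ denotes the $U$-map of $\partial E_{j}$, then
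\[
U_{1}^{k_{1}}\cdots U_{N}^{k_{N}}\Phi(\sigma_{k})=\Phi(U^{k}\sigma_{k})=[\emptyset]\otimes[\emptyset].
\]
Comparing coefficients of the empty generator of $\partial E$ gives $[z_{\zeta}]=[\emptyset]$. By Lemma \ref{lem:cycle}, $z_{\zeta}$ contains a generator $\beta$ made of low orbits. Hence there is a broken $J$-holomorphic current from some generator $\alpha$ of $z$ to $\beta\sqcup\zeta$.

\emph{The action estimate.} We integrate over this current a form smaller than $\omega$. Take a non-decreasing function $q$ which equals $0$ for $s\leq\kappa$, equals $s$ on $[2\kappa,1-2\kappa]$, and equals $1$ for $s\geq1-\kappa$. Put
\[
\omega'=d\big(\lambda-(1-q)\eta\big)=q'\,ds\wedge\eta+\big(1-(1-q)u\big)\,d\lambda .
\]
Near $E$ we have $u=0$ and $q=s$, so $\omega'=\omega$. Elsewhere $J$ preserves the splitting, so $d\lambda$ is non-negative on complex lines. Where $q'\neq0$ we have $\dot\lambda_{s}=\eta$, so $ds\wedge\eta$ is non-negative on complex lines as well. Thus $\omega'$ is non-negative on all complex lines.

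On the positive end $\omega'=d\lambda$. On the negative end modelled on $S^{3}$ we have $\omega'=d(\lambda-\eta)=(1-u)d\lambda$. We use these same forms on the corresponding symplectization levels. On the ends and levels over $\partial E$ we use the differential of the contact form of $\partial E$. Near $E$, the primitive of $\omega'$ differs from the standard Liouville form by an exact form. Stokes' theorem, summed over all levels, gives
\[
A(\alpha)-\int_{\beta}(\lambda-\eta)-A(\zeta)\geq0 .
\]
The integral over $\beta$ is non-negative by (3). Hence $c_{k}(E)=A(\zeta)\leq A(\alpha)\leq c_{k}(\lambda)$.
\end{proof}

\section{Refilling the binding orbit}\label{sec:filling}
Let $Y=L(p,1)$, and let $\lambda,\gamma,T,\tau$ be as in Theorem \ref{thm:core}.

\subsection{Coordinates near the binding}
For $z\in\CC$ write $g=\pi|z|^{2}$, and let $\varphi\in\RR/\ZZ$ be the argument of $z$ in full turns. Near a simple orbit, a Martinet tube gives coordinates in which the contact form is $H(dt+g\,d\varphi)$ with $t\in\RR/\ZZ$. After replacing $z$ by $\sqrt{H}z$, we have near $\gamma$
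\begin{equation}\label{eq:tube}
\lambda=H(t,z)\,dt+g\,d\varphi,\qquad H=T+O(|z|^{2}).
\end{equation}
Parametrized by $t$, the Reeb flow is a Hamiltonian flow in $z$ with $\dot\varphi=-\partial_{g}H$. The value of $\lambda$ on its velocity is $H-g\,\partial_{g}H$.

Let $l$ and $m$ be the classes of the $t$-circle and the $\varphi$-circle on a small torus around $\gamma$. The boundary of the Birkhoff disk is a $(p,r)$-cable with $r\equiv-1\pmod p$; see \cite[\S3]{Shi}. We choose the framing so that this boundary is $pl-m$. Then the isomorphism $n:H_{1}(Y\setminus\gamma)\to\ZZ$ satisfies $n(l)=1$ and $n(m)=p$.

The radial section $\partial_{g}$ of $\xi$ winds once along $m$. It also winds once along $pl-m$, which bounds a disk positively transverse to $R$. So it winds $2/p$ times along $l$, relative to the trivialization which defines $\rho$. If $\theta$ is the rotation number of $\gamma$ in the coordinates (\ref{eq:tube}), this gives $\rho(\gamma)=\theta+2/p$, in agreement with \cite[Lemma 3.3]{Shi}. By dynamical convexity, $\theta>-1/p$. Fix
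\[
-1/p<\theta_{1}<\theta,\qquad\text{with }\theta_{1}>0\text{ if }\theta>0 .
\]

\begin{lem}\label{lem:concave}
We can choose the coordinates, with this framing, so that $F=H-T+\theta_{1}g$ has negative definite Hessian in $z$ near $\gamma$.
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{lem:concave}]
A linear symplectic change of $z$ depending periodically on $t$ preserves the form of (\ref{eq:tube}). By Floquet theory, we may therefore assume that the linearized flow is $e^{2\pi i\theta t}\exp(tB)$. Here either $B=0$, or $2\theta\in\ZZ$ and $B$ has real eigenvalues. In the second case we conjugate $B$ to $\left(\begin{smallmatrix}0&-b\\c&0\end{smallmatrix}\right)$, with $b$ and $c$ bounded below by a negative number arbitrarily close to zero. Then the linearized flow turns every vector at a speed greater than $\theta_{1}$. This is equivalent to the assertion.
\end{proof}

In particular $\dot\varphi>\theta_{1}$ near $\gamma$, so $dt+p\,d\varphi$ is positive on $R$ there.

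\begin{lem}\label{lem:closed}
There is a closed $1$-form $\eta_{0}$ on $Y\setminus\gamma$ in the class $n$ such that $\eta_{0}(R)>0$, and $\eta_{0}=dt+p\,d\varphi$ near $\gamma$. It satisfies $\int_{Y\setminus\gamma}\eta_{0}\wedge d\lambda=pT$.
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{lem:closed}]
Take any closed form $\eta_{1}$ in the class $n$ which equals $dt+p\,d\varphi$ near $\gamma$. Compactify $Y\setminus\gamma$ by adding the torus $r=0$, where $r=|z|$. Both $R$ and $\eta_{1}$ extend smoothly.

The integral of $\eta_{1}(R)$ is positive for every ergodic invariant measure. On the boundary torus the function itself is positive. For a measure in the interior, close up long recurrent segments of a typical trajectory by short arcs. This identifies the integral with the frequency at which the trajectory crosses the Birkhoff disk. The frequency is positive, because every trajectory crosses the disk, and so some flow box over a compact part of its interior has positive measure.

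It follows that the average of $\eta_{1}$ over a sufficiently long time interval is positive on $R$. This average has the form $\eta_{1}+dG$, with $G$ smooth on the compactification. Put $\eta_{0}=\eta_{1}+d(\chi G)$. Here $\chi(r)\in[0,1]$ vanishes near $r=0$, equals $1$ outside a thin tube, and has $|r\chi'|$ as small as we like. In the tube, $\eta_{1}(R)+\chi\,dG(R)$ is a convex combination of two positive functions. The remaining term $G\,d\chi(R)$ is small, since $dr(R)/r$ is bounded. Thus $\eta_{0}(R)>0$.

Finally, $\int\eta_{0}\wedge d\lambda$ is the $d\lambda$-area of the Birkhoff disk, which is $pT$.
\end{proof}

\subsection{The contact forms on $S^{3}$}
Fix a small irrational number $\varepsilon>0$ and numbers $0<\tau'<\tau''<\tau$. We construct a contact form $\lambda_{\delta}$ for each small $\delta>0$.

First we make the flow linear near $\gamma$. Take a smooth concave non-decreasing function $\psi$ with $\psi(x)=x$ for $x\leq-2$ and $\psi(x)=-1$ for $x\geq-1/2$. Replace $H$ by
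\[
H_{\delta}=T-\theta_{1}g+\delta\,\psi(F/\delta).
\]
This changes $H$ only where $|z|=O(\sqrt\delta)$. On a tube $g\leq c\delta$, with $c>0$ independent of $\delta$, we have $H_{\delta}=T-\delta-\theta_{1}g$. The following properties are immediate from the formula.
\begin{enumerate}
\item[(a)] $|\dot z|\leq C|z|$ for a constant $C$ independent of $\delta$. Where $|z|=O(\sqrt\delta)$, we have $H_{\delta}-g\,\partial_{g}H_{\delta}=T+O(\delta)$.
\item[(b)] At each point, $\dot\varphi$ lies between $\theta_{1}$ and its value for $H$.
\item[(c)] $H_{\delta}+\theta_{1}g$ is concave in $z$. So the linearized flow turns every vector at speed at least $\theta_{1}$.
\end{enumerate}

Next we attach a solid torus. Consider $T^{2}\times\RR^{2}$ with the Liouville form $f\,dt+g\,d\varphi$. The tube with $\gamma$ removed is part of the hypersurface $\{f=H_{\delta},\ g>0\}$. Introduce the coordinates
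\[
t'=-\varphi,\qquad\varphi'=t+p\varphi,\qquad f'=pf-g,\qquad g'=f .
\]
The Liouville form becomes $f'dt'+g'd\varphi'$. The $t'$-circle and the $\varphi'$-circle represent $l'=pl-m$ and $m'=l$.

Near $g=0$ the hypersurface is the product of $T^{2}$ with a segment ending at $(f',g')=(p(T-\delta),T-\delta)$. Continue it by the segment
\begin{equation}\label{eq:segment}
f'+\varepsilon g'=(p+\varepsilon)(T-\delta),\qquad 0\leq g'\leq T-\delta .
\end{equation}
Round the corner within distance $\delta^{2}$, turning the tangent monotonically. Collapse the $\varphi'$-circles at $g'=0$. The hypersurface is transverse to the radial vector field of $\RR^{2}$, so the Liouville form restricts to a contact form $\lambda_{\delta}$. The two solid tori have meridians $l'$ and $m'$, so the resulting manifold is $S^{3}$.

On the $T^{2}$-invariant part, the direction of the Reeb flow is a non-negative combination of
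\begin{equation}\label{eq:directions}
l+\theta_{1}m=-\theta_{1}l'+(1+p\theta_{1})m'\qquad\text{and}\qquad l'+\varepsilon m' .
\end{equation}
Extend $\eta_{0}$ by $d\varphi'$ to the complement of the new core circle, and extend $n$ accordingly. By (b) and (\ref{eq:directions}), $\eta_{0}$ is positive on the Reeb vector field of $\lambda_{\delta}$. It therefore defines an open book with disk pages which supports $\ker\lambda_{\delta}$. Hence $\lambda_{\delta}$ is tight \cite{Gi}.

Let $W$ be the solid torus $\{g'\leq\tau''\}$ in the part (\ref{eq:segment}). Choose a function $v(g')$ with $0\leq v'\leq1$ which vanishes near $0$ and equals $\tau'$ near $\tau''$. Define a smooth $1$-form on $S^{3}$ by
\[
\eta=\begin{cases}
v(g')(d\varphi'-\varepsilon\,dt')+\tau'\varepsilon\,dt'&\text{on }W,\\
\tau'\eta_{0}&\text{outside }W.
\end{cases}
\]
On $W$ we have $d\lambda_{\delta}=dg'\wedge(d\varphi'-\varepsilon\,dt')$, so $d\eta=v'\,d\lambda_{\delta}$. Thus $(\lambda_{\delta},\eta)$ satisfies conditions (1) and (2) of Proposition \ref{prp:layer}, with $\mathrm{supp}\,u\subset W$. By (a) and (b), the constant $M$ can be chosen independently of $\delta$.

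The added solid torus has volume $(p+\varepsilon)T^{2}+O(\delta)$. Therefore
\begin{equation}\label{eq:volume}
\lim_{\delta\to0}\Vol(S^{3},\lambda_{\delta})=\Vol(Y,\lambda)+(p+\varepsilon)T^{2}.
\end{equation}
The hypersurfaces for different $\delta$ are radial graphs over the same set. They agree near the outer boundary of the tube, and they converge uniformly as $\delta\to0$. Radial projection therefore gives identifications
\begin{equation}\label{eq:conformal}
\lambda_{\delta}\cong e^{h}\lambda_{\delta'},\qquad\text{where }\|h\|_{C^{0}}\to0\text{ as }\delta,\delta'\to0 .
\end{equation}

\subsection{Periodic orbits after refilling}
We write $\rho'$ for the rotation number in $S^{3}$. Relative to its global trivialization, the radial section winds once along $l'$ and once along $m'$. Over the solid torus $Y\setminus\gamma$, the two trivializations of $\xi^{\otimes p}$ differ by a multiple of the class $n$. Along $l=m'$, the winding of the radial section has changed from $2/p$ to $1$. Hence, for orbits in this solid torus,
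\begin{equation}\label{eq:rho}
\rho'=\rho+\Big(1-\frac2p\Big)n .
\end{equation}

\begin{lem}\label{lem:orbits}
Let $L>0$. For sufficiently small $\delta$, every periodic orbit $y$ of $\lambda_{\delta}$ with $A(y)\leq L$ has $\rho'(y)>0$. If moreover $\rho'(y)\leq1$, then $y$ is disjoint from $W$, $n(y)=1$ and $A(y)>\tau'$.
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{lem:orbits}]
There are three cases.

\emph{(i) The orbit avoids all modifications.} It is then an orbit of $\lambda$. The assertion follows from (\ref{eq:rho}), the bound $\rho>1/p$ and the hypothesis of Theorem \ref{thm:core}.

\emph{(ii) The orbit lies in the $T^{2}$-invariant part.} Since $\varepsilon$ is irrational, the only simple orbit in the straight part of (\ref{eq:segment}) is the core. It has $\rho'=1+\varepsilon$. Any other orbit has a class $al'+bm'$ with $a,b\in\ZZ$ and $b=n(y)\geq1$. Its linearized flow is a shear in the radial frame, so $\rho'(y)=a+b$. Both vectors in (\ref{eq:directions}) satisfy $a>-b/p$. Hence $\rho'(y)>b/2$. If $\rho'(y)\leq1$, then $(a,b)=(0,1)$ and $A(y)=g'=T+O(\delta)$.

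\emph{(iii) The orbit meets the remaining region where $H_{\delta}\neq H$.} By (a) and the action bound, it stays in a tube $|z|=O(\sqrt\delta)$. It has a class $kl+wm$ with $k\geq1$ bounded in terms of $L$, and $A(y)=kT+O(\delta)>\tau'$. By (c),
\[
\rho(y)\geq k(\theta_{1}+2/p)>k/p .
\]
In particular $\rho'(y)>0$. Suppose $\rho'(y)\leq1$. For $p\geq3$, equation (\ref{eq:rho}) then forces $n(y)=1$, since $1/p+2(1-2/p)\geq1$.

For $p=2$ we have $\rho'=\rho$, so $k=1$ and $\theta_{1}\leq0$. By the choice of $\theta_{1}$, this means $\theta\leq0$. Every solution of the linearized flow along $\gamma$ then advances by less than one full turn in one period. By (b) and comparison of differential equations on the circle, the same is true of $y$ when $\delta$ is small. So $w\leq0$. Since $n(y)=1+2w$ is positive, we get $n(y)=1$.
\end{proof}

\begin{lem}\label{lem:positive}
Let $L>0$ and let $\delta$ be sufficiently small. There are $L$-positive forms $\lambda'$, arbitrarily $C^{1}$-close to $\lambda_{\delta}$, such that $(\lambda',\eta)$ satisfies conditions (1)--(3) of Proposition \ref{prp:layer} with $\mathrm{supp}\,u\subset W$.
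\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{lem:positive}]
Apply Lemma \ref{lem:orbits} with the bound $2L$. By compactness, its conclusion persists under $C^{2}$-small perturbations supported outside $W$. The orbits in $W$ are non-degenerate, so one such perturbation makes the whole form non-degenerate.

There are now finitely many orbits $y$ with $A(y)\leq L$ and $0<\rho'(y)<1$. Each has $n(y)=1$ and so is simple. Since $n(y^{2})=2$, we have $\rho'(y^{2})>1$. Thus $1/2<\rho'(y)<1$, and $y$ is elliptic.

Take coordinates as in (\ref{eq:tube}) near $y$, with the framing of the global trivialization, in which
\[
H=A(y)-\rho'(y)g+O(|z|^{3}).
\]
Cutting off the remainder in a thin tube is a $C^{2}$-small change. In a still thinner tube, replace $H$ by a function of $g$ such that $-\partial_{g}H$ stays in $(1/2,1)$ and is as close to $1$ as we like at $g=0$. This change is $C^{1}$-small. It arranges $1-A(y)/L<\rho'(y)<1$.

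The last tube is invariant, so no orbit outside it is affected. Apart from covers of $y$, an orbit inside it has a class $kl+wm$ with $1/2<w/k<1$. Its rotation number is $\rho'=w\geq2$. So no new orbit of action at most $L$ has $\rho'\leq1$. After treating each $y$ in this way, a final small perturbation outside $W$ restores non-degeneracy. The result $\lambda'$ is $L$-positive.

All changes were $C^{1}$-small and were made where $d\eta=0$. So (1) and (2) still hold. A low orbit is disjoint from $W$ and has $n=1$. Hence $\int_{y}\eta=\tau'<A(y)$, which is (3).
\end{proof}

\section{Proof of Theorem \ref{thm:core}}\label{sec:final}
Fix $\varepsilon$, $\tau'$ and $\tau''$ as in Section \ref{sec:filling}, and let $\kappa>0$. We first make two choices which will not depend on $k$ or $\delta$.

On $(0,1)\times(Y\setminus\gamma)$, consider the symplectic form
\[
\omega=d(\lambda+s\tau'\eta_{0})=\tau'\,ds\wedge\eta_{0}+d\lambda .
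\]
By Lemma \ref{lem:closed}, $\int\omega^{2}=2\tau'pT$. By Darboux's theorem and the Vitali covering theorem, this manifold contains a finite disjoint union $E$ of closed irrational ellipsoids with
\begin{equation}\label{eq:packing}
\int_{E}\omega^{2}>2\tau'pT-\kappa .
\end{equation}

Next, take $\lambda_{*}$ to be a constant slightly greater than $1$ times $\lambda_{\delta_{0}}$, for a small $\delta_{0}$. By (\ref{eq:volume}) we may assume that
\begin{equation}\label{eq:star}
\Vol(S^{3},\lambda_{*})<\Vol(Y,\lambda)+(p+\varepsilon)T^{2}+\kappa .
\end{equation}
By (\ref{eq:conformal}) we may also assume that, for every small $\delta$, there is a function $h<0$ with $\lambda_{\delta}\cong e^{h}\lambda_{*}$.

Now fix $k$ and choose $L>4Mc_{k}(\lambda_{*})$. Take $\delta$ small enough for Lemma \ref{lem:positive}, and so small that $\lambda_{\delta}=\lambda$ near the projection of the compact set $E$ to $Y\setminus\gamma$. Then $E$ embeds in
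\[
\big((0,1)\times(S^{3}\setminus W),\ d(\lambda_{\delta}+s\eta)\big).
\]
Let $\lambda'$ be given by Lemma \ref{lem:positive}, sufficiently $C^{1}$-close to $\lambda_{\delta}$. By Moser's argument, the embedding of $E$ persists when $\lambda_{\delta}$ is replaced by $\lambda'$. By Gray's theorem, $\lambda'\cong e^{h}\lambda_{*}$ with $h<0$, so $c_{k}(\lambda')\leq c_{k}(\lambda_{*})$. Proposition \ref{prp:layer} now gives
\[
c_{k}(E)\leq c_{k}(\lambda')\leq c_{k}(\lambda_{*}).
\]

Thus $c_{k}(E)\leq c_{k}(\lambda_{*})$ for every $k$. Let $k\to\infty$. By (\ref{eq:weyl}) and (E5), $\int_{E}\omega^{2}\leq\Vol(S^{3},\lambda_{*})$. Together with (\ref{eq:packing}) and (\ref{eq:star}), this yields
\[
2\tau'pT<\Vol(Y,\lambda)+(p+\varepsilon)T^{2}+2\kappa .
\]
Letting $\kappa\to0$, $\varepsilon\to0$ and $\tau'\to\tau$, we obtain $\Vol(Y,\lambda)\geq pT(2\tau-T)$. \qed

\end{document}
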